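# Local symmetries of holomorphic geometric structures on compact Kähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, on a compact Kähler manifold which is not uniruled, the orbits of the local symmetries of any holomorphic rigid geometric structure are built from a bounded symmetric domain and complex tori. In particular, such a structure is locally homogeneous everywhere as soon as it is so on one open set. We also describe the compact Kähler manifolds, uniruled or not, on which local symmetries have an open orbit.

## 1 Introduction

We will prove that Hermitian symmetric spaces and complex tori are the only sources of local symmetry for holomorphic rigid geometric structures on non-uniruled compact Kähler manifolds. McKay [M1] showed that a holomorphic parabolic geometry on a Calabi–Yau manifold is covered by a translation invariant geometry on a torus. He conjectured that such geometries lead to locally Hermitian symmetric varieties when $c_1<0$. Our theorems establish this dichotomy for the Killing fields of all rigid structures, including Cartan geometries with any model and any curvature. The Killing fields may be multivalued and incomplete, and their orbits may have any dimension. We do not use the abundance conjecture.

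## 2 Review of the literature

Single valued vector fields on compact Kähler manifolds are understood. If the manifold is not uniruled, they generate a compact torus [Fu, Li]. Homogeneous manifolds were classified by Borel and Remmert [BR], and almost homogeneous ones are fiber bundles over tori [BO]. Theorems 1 and 3 below are the analogues for multivalued vector fields.

For multivalued fields, the closest result is the theorem of Nadel [N] and Frankel [Fr]. If $c_1<0$, the identity component of the automorphism group of the universal cover is semisimple, and it comes from a locally symmetric factor of a finite covering space. This concerns complete vector fields, whereas Killing fields are usually incomplete, already for projective structures on curves. Theorem 2 removes completeness, and Theorem 1 removes the hypothesis on $c_1$.

Particular structures have been classified. Jahnke and Radloff treated flat projective and conformal structures on projective manifolds [JR1, JR2]. McKay treated parabolic geometries on varieties of general type [M2, Theorem 10]. For general rigid structures, Dumitrescu proved local homogeneity in affine type on Calabi–Yau manifolds [D1], and constructed Killing fields along the fibers of the algebraic reduction [D2]; see also [BD].

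Gromov [Gr] proved that if the local automorphisms of a rigid structure of algebraic type have a dense orbit, then they have an open one. It is a general problem to decide when this orbit is the whole manifold; see [Fra] for positive results and [DG] for counterexamples. Theorem 3 answers it for non-uniruled compact Kähler manifolds.

Several ideas below are borrowed. Lemma 3 is a leafwise form of Demailly's integration by parts [De], which was applied to foliations with trivial canonical class in [LPT]. Lemma 1(2) is the usual Chern–Weil computation for variations of Hodge structure. The lattice argument in the proof of Theorem 2 follows the pattern of [Fr, FW]. The main new step is to combine Demailly's argument with harmonic metrics, by separating the inner and outer parts of the monodromy (Lemma 4 and Proposition 5). The preprints [CaP, DPPT, O] are needed only for nonprojective manifolds.

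## 3 Symmetry algebras

Manifolds are connected, coverings are unramified, and $\tilde M$ is the universal cover of $M$. A compact Kähler manifold is not uniruled exactly when its canonical bundle is pseudoeffective [BDPP, O].

**Definition.** A *symmetry algebra* on a compact complex manifold $M$ is a finite dimensional complex Lie algebra $\mathfrak g$ of holomorphic vector fields on $\tilde M$ which is invariant under $\pi_1(M)$. The action of $\pi_1(M)$ on $\mathfrak g$ is its *monodromy*.

Equivalently, $\mathfrak g$ is a locally constant sheaf of finite dimensional Lie algebras of vector fields on $M$. Write $\mathfrak g(x)\subset T_xM$ for the space of values at $x$. On the Zariski open set $M^\circ$ where their dimension is maximal, these spaces define a foliation $\mathcal F$.

**Example.** The local Killing fields of a holomorphic rigid geometric structure form a symmetry algebra [A, Gr]. So do the local infinitesimal automorphisms of a holomorphic Cartan geometry.

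**Example.** Let $D,D'$ be bounded symmetric domains, possibly points. Let $\Gamma\subset\operatorname{Aut}^0D\times\operatorname{Aut}^0D'$ be a torsion-free cocompact lattice, and put
$$S=\Gamma\backslash(D\times D').$$
The complexified Lie algebra of $\operatorname{Aut}^0D$ is a symmetry algebra on $S$. It spans a subbundle $TD\subset TS$, whose leaves we call *$D$-leaves*. They can be dense even when $D'$ is not a point.

**Example.** On any smooth family of complex tori, the periods are commuting multivalued vertical vector fields. They span a symmetry algebra.

The main theorem says that these last two examples account for everything.

**Theorem 1.** *Let $\mathfrak g$ be a symmetry algebra on a compact Kähler manifold $M$ with pseudoeffective canonical bundle. After replacing $M$ by a finite covering space, there is a holomorphic submersion with connected fibers $f\colon M\to S=\Gamma\backslash(D\times D')$ with the following properties.*

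1. *At every point, $df(\mathfrak g(x))=TD$. Every $D$-leaf is dense in $S$.*
2. *The general leaf of $\mathcal F\cap\ker df$ is the image of a connected complex Lie subgroup of a compact complex torus, under a holomorphic immersion of that torus into a fiber of $f$.*

In general type the tori disappear and the fibration splits.

**Theorem 2.** *Let $\mathfrak g$ be a symmetry algebra on a projective manifold $M$ of general type. Then a finite covering space of $M$ is a product $S\times Y$, where $S=\Gamma\backslash(D\times D')$ has all $D$-leaves dense, and $\mathfrak g$ consists of vector fields on the factor $D$. It is the pullback of the algebra of holomorphic vector fields on the compact dual $\check D$ by a local biholomorphism $D\to\check D$.*

**Remark.** The fibration in Theorem 1 need not be locally trivial: the families of abelian surfaces in [JR1] have transitive symmetry algebras. The Kähler hypothesis is needed. On an Inoue surface of type $S_M$, the translations of the upper half plane span a symmetry algebra for which the conclusion fails.

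## 4 Hermitian symmetric spaces

Let $\mathfrak g$ be complex semisimple, with Killing form $B$ and adjoint group $G$. Let $\mathfrak p$ be a parabolic subalgebra with abelian nilradical, containing no simple factor. Then
$$\mathfrak g=\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1,\qquad \mathfrak p=\mathfrak g_0\oplus\mathfrak g_1,$$
where $\mathfrak g_j$ is the $j$-eigenspace of $\operatorname{ad}E$ for some $E\in\mathfrak g_0$. The variety $G/P$ is the compact dual of a bounded symmetric domain $D$. Let $G_0\subset G$ be the centralizer of $E$.

**Lemma 1.**

1. *For $Y\in\mathfrak g_{-1}$ and $X\in\mathfrak g_1$, the trace of $\operatorname{ad}[Y,X]$ on $\mathfrak g_{-1}$ is $\frac12B(Y,X)$.*
2. *Suppose that $\mathfrak g$ is simple. If $W\ne0,\mathfrak g$ is a graded subspace with $[\mathfrak g_{-1},W]\subset W$, then $\dim W_1<\dim W_{-1}$.*

*Proof.* For $A\in\mathfrak g_0$ we have $B(E,A)=-2\operatorname{tr}_{\mathfrak g_{-1}}\operatorname{ad}A$. Also $B(E,[Y,X])=-B(Y,X)$. This gives (1).

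For (2), use the Hermitian product given by a compact real form containing $iE$. Let $A_i=\operatorname{ad}Y_i$, for an orthonormal basis $Y_i$ of $\mathfrak g_{-1}$. The adjoints $A_i^*$ span $\operatorname{ad}\mathfrak g_1$. The operator $\sum[A_i^*,A_i]$ lies in the center of $\operatorname{ad}\mathfrak g_0$ and is positive on $\mathfrak g_1$, so it equals $c\operatorname{ad}E$ with $c>0$. If $\varpi$ is the orthogonal projection to $W$, then
$$c(\dim W_1-\dim W_{-1})=\sum\operatorname{tr}\big(\varpi[A_i^*,A_i]\big)=-\sum\|(1-\varpi)A_i^*\varpi\|^2 .$$
If this vanishes, $W$ is invariant under $\mathfrak g_{\pm1}$, and so is an ideal. ∎

We use Simpson's uniformization theorem [S, Theorem 1 and §§8–9] in the following form. Let $Q$ be a holomorphic principal $G_0$-bundle on a compact Kähler manifold $Z$, and let $\theta\colon TZ\to Q\times_{G_0}\mathfrak g_{-1}$ be holomorphic. Suppose that $(Q\times_{G_0}\mathfrak g,\operatorname{ad}\theta)$ is a direct sum of stable systems of Hodge bundles with vanishing real Chern classes. Then there is a holomorphic map $p\colon\tilde Z\to D$, equivariant for a homomorphism $\pi_1(Z)\to\operatorname{Aut}^0D$, whose differential is identified with $\theta$.

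**Lemma 2.** *Let $f\colon N\to S$ be a holomorphic map from a compact manifold, where every $D$-leaf is dense in $S$. Let $\mathfrak g$ be a symmetry algebra on $N$ with $df(\mathfrak g(x))=TD$ everywhere. Then every nonempty closed subset invariant under the local flows of $\mathfrak g$ maps onto $S$.*

*Proof.* The image is closed, and it meets each $D$-leaf in an open subset of that leaf. So it contains a leaf. ∎

## 5 Transverse volume forms

A *weight* on $K_M$ is a singular volume form, written $e^\varphi|dx|^2$ in holomorphic coordinates. The bundle $K_M$ is pseudoeffective when it has a weight with $\varphi$ plurisubharmonic (psh). On a compact manifold, such a volume form is bounded.

**Lemma 3.** *Let $\mathcal K$ be a regular holomorphic foliation of a dense Zariski open subset $U$ of a compact Kähler manifold $(M,\omega)$. Let $\eta$ be a bounded differential form on $U$. Suppose that $\eta=e^\phi|dz|^2$ in foliation charts with plaques $z=\text{const}$, where $\phi$ is the sum of a psh function and a smooth function. If $\phi$ is psh or identically $-\infty$ on each plaque, then it is constant on almost every plaque.*

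*Proof.* Let $n=\dim M$, and let $k$ be the dimension of the leaves. We can assume $k\ge1$. Since $e^\phi$ is psh on plaques, $m=dd^c\eta\wedge\omega^{k-1}$ is a positive measure on $U$.

Take a quasi-psh function $\psi\le-1$, smooth on $U$ and tending to $-\infty$ along $M\setminus U$. The form $dd^c\psi$ is integrable on $U$. Integration by parts with $\max(\psi,-R)$ gives
$$\int_{\psi>-R}d\psi\wedge d^c\psi\wedge\omega^{n-1}=O(R).$$
Put $\chi_R=\chi(\psi/R)$, where $\chi$ is a smooth increasing function equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. Then $\chi_R$ has compact support in $U$, increases to $1$ there, and satisfies $\|dd^c\chi_R\|_{L^1}=O(1/R)$. As $\eta$ is bounded,
$$\int\chi_R\,dm=\int\eta\wedge\omega^{k-1}\wedge dd^c\chi_R\longrightarrow0 .$$
So $m=0$. By Fubini's theorem, $e^\phi$ is harmonic for $\omega$ on almost every plaque. There it is either zero or smooth and positive. In the second case, $0=\Delta\phi+|d\phi|^2$ and $\Delta\phi\ge0$ force $d\phi=0$. ∎

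We now construct forms to which this lemma applies. Let $\mathfrak g\neq0$ be a symmetry algebra with monodromy in $\operatorname{Aut}^0\mathfrak g$, and let $r$ be the rank of $\mathcal F$. Let $\mathfrak s$ be the quotient of $\mathfrak g$ by its radical. Let $L\subset\operatorname{Aut}^0\mathfrak s$ be the Zariski closure of the monodromy. Its Lie algebra is a subalgebra of $\mathfrak s$, whose preimage $\mathfrak g_L\subset\mathfrak g$ is again a symmetry algebra. We identify representations of $\pi_1(M)$ with flat bundles.

**Lemma 4.** *There are an irreducible $L$-module $V_1$, an irreducible $\pi_1(M)$-module $V_2$, an integer $q\ge1$, and a nonzero section*
$$u\in H^0\big(M,(\Lambda^rTM)^{\otimes q}\otimes V_1\otimes V_2\big)$$
*with the following property. Locally on a dense Zariski open set, $u=e^{\otimes q}\otimes a\otimes b$, where $e$ is a frame of $\Lambda^r\mathcal F$, the holomorphic map $[a]$ to $\mathbb P(V_1)$ is $\mathfrak g_L$-equivariant, and the holomorphic map $[b]$ to $\mathbb P(V_2)$ is constant along $\mathcal F$.*

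*Proof.* The $r$-th exterior power of evaluation is a holomorphic section $v$ of $\Lambda^rTM\otimes\Lambda^r\mathfrak g^*$. On $M^\circ$ it has the form $e\otimes w$. The local flows of $\mathfrak g$ act on $\mathfrak g$ by inner automorphisms and preserve $v$, so $[w]$ is $\mathfrak g$-equivariant.

Take a composition series of the $\operatorname{Aut}^0\mathfrak g$-module $\Lambda^r\mathfrak g^*$. Choose the smallest term containing all values of $w$, and project to its irreducible quotient $W$. This gives a nonzero holomorphic section $\bar v=e\otimes\bar w$ of $\Lambda^rTM\otimes W$.

The image of $\operatorname{Der}\mathfrak g$ in $\mathfrak{pgl}(W)$ is semisimple. The inner derivations map onto an ideal $\mathfrak s'$ in it, so $\mathfrak s'$ is a quotient of $\mathfrak s$. Hence $W=W_1\otimes W_2$, where $\mathfrak s'$ acts on $W_1$ and the complementary ideal acts on $W_2$. Each element of $\operatorname{Aut}^0\mathfrak g$ acts as $g_1\otimes g_2$ with $\det g_1=1$. Its action on $\mathfrak s'$ determines $g_1$ up to an $m$-th root of unity, where $m=\dim W_1$.

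Let $k$ be the generic rank of the tensor $\bar w\in W_1\otimes W_2$, and put $U_i=(\Lambda^kW_i)^{\otimes m}$. Then $\operatorname{Aut}^0\mathfrak g$ acts on each $U_i$. The action on $U_1$ factors through $\operatorname{Aut}^0\mathfrak s$, and inner derivations act on $U_2$ by scalars. The tensor $\Lambda^k\bar w$ generically has rank one. So with $q=km$, the section $(\Lambda^k\bar v)^{\otimes m}$ generically has the form $e^{\otimes q}\otimes a_0\otimes b_0$, with $[a_0]$ and $[b_0]$ equivariant. In particular, $[b_0]$ is constant along $\mathcal F$.

Finally, project as before to irreducible subquotients, using a composition series of $U_1$ for $L$ and one of $U_2$ for $\pi_1(M)$. ∎

Assume from now on that $M$ is Kähler. By Corlette's theorem and the Siu–Sampson formula [Co], $V_1$ and $V_2$ carry pluriharmonic metrics. The function $h\mapsto\log h(w,w)$ is convex on the symmetric space of Hermitian metrics. Therefore $\log\|w\|$ is psh for every local flat section $w$. In particular, $\log\|b\|$ is psh along $\mathcal F$.

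**Definition.** A foliation of a dense Zariski open subset of $M$ is *negligible* if, on every finite covering space of $M$, it is tangent to the fibers of every dominant meromorphic map to a projective manifold of general type.

**Proposition 5.** *Suppose that $K_M$ is pseudoeffective. Let $\gamma\colon\tilde M\to N$ be a holomorphic map to a Kähler manifold, equivariant for an action of $\pi_1(M)$ by holomorphic isometries. Put $\mathcal K=\mathcal F\cap\ker d\gamma$. If $\log\|a\|$ is psh along $\mathcal K$, then it is pluriharmonic along $\mathcal K$, and $\mathcal K$ is negligible.*

*Proof.* Take any psh weight $e^\varphi|dx|^2$ on $K_M$. The $(r,r)$-vector
$$\nu=(\|a\|\,\|b\|)^{2/q}\,e\wedge\bar e$$
is well defined. It is bounded, because $u$ is holomorphic on all of $M$. Let $j$ be the generic rank of $d\gamma|_{\mathcal F}$, and consider the bounded form
$$\eta=\big(\nu\lrcorner\,e^\varphi|dx|^2\big)\wedge\gamma^*\omega_N^{\,j}.$$

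On a dense Zariski open set, choose local coordinates $(z,y,t)$ with $\mathcal F=\{dz=0\}$ and $\mathcal K=\{dz=dy=0\}$. Take for $e$ the coordinate frame. Since $\gamma$ is independent of $t$, up to a constant factor we have $\eta=e^\phi|dz\,dy|^2$, where
$$\phi=\varphi+\tfrac2q\log\|a\|+\tfrac2q\log\|b\|+\log J(z,y)$$
and $J$ is smooth and positive. The first three terms are psh along $\mathcal K$, and the last is constant along it. By Lemma 3, each term is pluriharmonic on almost every plaque. By continuity, $\log\|a\|$ is pluriharmonic on every plaque.

All of these data pull back to finite coverings. So it remains to consider a dominant meromorphic map $h\colon M\dashrightarrow Y$ with $Y$ of general type. Resolve it on a Kähler modification $M'$. Since $K_{M'}$ is pseudoeffective, every torsion-free quotient of $\Omega^1_{M'}$ has pseudoeffective determinant ([CP]; [CaP, Theorem 1.4] in the Kähler case). Hence $K_{M'}-h^*K_Y$ is pseudoeffective.

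As $K_Y$ is big, we can therefore choose $\varphi$ with $dd^c\varphi\ge h^*\omega_Y$ on a dense Zariski open set, for some Kähler form $\omega_Y$. Here we use that psh weights extend across sets of codimension two, and so descend to $M$. Since $\varphi$ is pluriharmonic on almost every plaque, $h$ is constant along $\mathcal K$. ∎

**Corollary 6.** *If $K_M$ is pseudoeffective, the orbit foliation of a solvable symmetry algebra is negligible. On a manifold of general type, every symmetry algebra is semisimple.*

*Proof.* Pass to a finite covering to apply Lemma 4. If $\mathfrak s=0$ then $V_1$ is the trivial line, so Proposition 5 applies with $\gamma$ constant. For the second statement, apply the first to the radical and the identity map of $M$. ∎

## 6 Proofs of the theorems

We use the functorial resolution of singularities [W]. It is a projective morphism, it is an isomorphism over the smooth locus, and it commutes with local biholomorphisms. Consequently local vector fields lift to it.

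We start with Theorem 2. Let $M$ have general type and dimension $n$. Let $M_{\rm can}$ be its canonical model [BCHM], and $Z\to M_{\rm can}$ the functorial resolution. Let $U\subset Z$ be the smooth locus of $M_{\rm can}$. The spaces $M$, $M_{\rm can}$ and $Z$ have the same fundamental group [T]. Away from a set of codimension two, the normal variety $M_{\rm can}$ is isomorphic to an open subset of $M$. So a symmetry algebra on $M$ extends over $M_{\rm can}$ and lifts to $Z$. These constructions commute with finite coverings.

**Lemma 7.** *Let $\mathfrak g$ be a symmetry algebra on $Z$. After a finite covering, $\tilde Z=D\times N$ for a bounded symmetric domain $D$, and $\pi_1(Z)$ acts diagonally, through $\operatorname{Aut}^0D$ on the first factor. The algebra $\mathfrak g$ consists of the vector fields on $D$ pulled back from $\check D$ by a local biholomorphism.*

*Proof.* By Corollary 6, $\mathfrak g$ is semisimple. We can assume that its monodromy is inner. Let $\mathcal G$ be the associated flat bundle, $\Pi\colon\mathcal G\to TZ$ the evaluation, and $\mathcal H=\ker\Pi$. This kernel is a subbundle on an open set $Z'$ whose complement has codimension at least two.

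The tangent sheaf of $M_{\rm can}$ is semistable for the canonical polarization [Gu]. So on a general complete intersection curve $C\subset U\cap Z'$ of high degree, $TZ|_C$ is semistable, of slope $-\mu<0$. The part of nonnegative slope in the Harder–Narasimhan filtration of $\mathcal G|_C$ is a bundle of parabolic subalgebras [AB, §10]. It maps to zero in $TZ|_C$, so lies in $\mathcal H$.

Parabolic subalgebras form finitely many compact conjugacy classes. Hence all fibers of $\mathcal H$ over $Z'$ are conjugate to one parabolic subalgebra $\mathfrak p$. It contains no simple factor, since $\mathfrak g$ acts faithfully. We obtain a $\mathfrak g$-equivariant map $\sigma\colon x\mapsto\mathcal H_x$ from the preimage of $Z'$ in $\tilde Z$ to $G/P$.

By equivariance, $d\sigma\colon TZ\to\mathcal G/\mathcal H$ is a left inverse of evaluation. The projector $\Pi\circ d\sigma$ extends to $Z$ by Hartogs' theorem. Its image is a regular foliation $\mathcal F$ of $Z$, containing every $\mathfrak g(x)$. As a direct summand of $TZ|_C$, the bundle $\mathcal F|_C$ is semistable of slope $-\mu$. The bundle of nilradicals $\mathcal N=\mathcal H^\perp\cong\mathcal F^*$ is then semistable of slope $\mu$ on $C$. So the bracket $\mathcal N\otimes\mathcal N\to\mathcal N$ vanishes, and we are in the situation of Section 4.

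We claim that $Z'=Z$. For $\xi\in\mathcal F_x^*$, define $X_\xi\in\mathfrak g$ by $B(X_\xi,Y)=\xi(Y(x))$. Take divergences with respect to a local holomorphic volume form on the leaves, and put
$$\tau(\xi)=d(\operatorname{div}X_\xi)_x\big|_{\mathcal F}.$$
This is a local holomorphic endomorphism of $\mathcal F^*$. For $x\in Z'$, grade $\mathfrak g$ so that $\mathcal H_x=\mathfrak g_0\oplus\mathfrak g_1$. Then $X_\xi\in\mathfrak g_1$ vanishes at $x$. For $Y\in\mathfrak g_{-1}$, Lemma 1 gives
$$\tau(\xi)(Y(x))=\operatorname{div}[Y,X_\xi](x)=-\operatorname{tr}_{\mathfrak g_{-1}}\operatorname{ad}[Y,X_\xi]=-\tfrac12\xi(Y(x)).$$
By continuity, $\tau=-\frac12$ everywhere. So $\xi\mapsto X_\xi$ is everywhere injective. Thus $\Pi$ maps onto $\mathcal F$ everywhere, proving the claim.

Now consider the system of Hodge bundles
$$\mathcal G/\mathcal H\ \oplus\ \mathcal H/\mathcal N\ \oplus\ \mathcal N$$
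with Higgs field $\operatorname{ad}d\sigma$. It splits according to the simple factors of $\mathfrak g$. Each summand is smoothly isomorphic to a flat bundle, so has vanishing real Chern classes.

Let $A$ be the pullback to $Z$ of the canonical polarization, and normalize $A$-degrees to be degrees on $C$. The three graded pieces are $A$-semistable of slopes $-\mu,0,\mu$; the middle one is a self-dual subbundle of $\operatorname{End}\mathcal F$. By Lemma 1, a nonzero Higgs invariant graded subsheaf $\mathcal W$ of lower rank in a simple summand satisfies
$$\deg_A\mathcal W\le\mu(\operatorname{rank}\mathcal W_1-\operatorname{rank}\mathcal W_{-1})\le-\mu .$$
Let $H$ be ample on $Z$. The degrees of subsheaves of a fixed bundle against the classes $A^iH^{n-1-i}$ are bounded above. So each summand is stable for the Kähler class $A+\varepsilon H$, when $\varepsilon>0$ is small.

Simpson's theorem gives an equivariant submersion $p\colon\tilde Z\to D$ with $\ker dp=\ker d\sigma$. The foliation $\mathcal F$ is a flat holomorphic connection for $p$. By compactness of $Z$, the pulled back metric of $D$ is comparable on $\mathcal F$ to a Kähler metric of $Z$. So all paths in $D$ lift horizontally. Since $D$ is simply connected, $\tilde Z=D\times N$. Deck transformations preserve both foliations, and $\sigma$ factors through a local biholomorphism $D\to G/P$. ∎

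The flows of $\mathfrak g$ preserve the smooth locus of $M_{\rm can}$. So the preimage $\hat U\subset\tilde Z$ of $U$ has the form $D\times N^\circ$.

By [EGZ, BEGZ], $K_Z$ has a psh weight $\varphi$ which is smooth and strictly psh on $U$, and satisfies
$$(dd^c\varphi)^n=e^\varphi|dx|^2\ \text{ on }U,\qquad\int_Ue^\varphi|dx|^2=\operatorname{vol}(K_Z).$$
Any psh weight on $K_Z$ which is locally bounded on $U$ has Monge–Ampère mass at most $\operatorname{vol}(K_Z)$ on $U$.

**Lemma 8.** *In any splitting given by Lemma 7, $\operatorname{Aut}^0D$ preserves $\varphi$.*

*Proof.* We first bound the weights $\alpha^*\varphi$, for $\alpha\in\operatorname{Aut}^0D$, from above. On a small coordinate ball, let $\psi$ be the Poincaré solution of the same equation. It tends to $+\infty$ at the boundary. Take a nonzero holomorphic function $h$ with $|h|\le1$, vanishing off $\hat U$. The function $\alpha^*\varphi+\varepsilon\log|h|-\psi$ has an interior maximum in $\hat U$. At that point $dd^c\alpha^*\varphi\le dd^c\psi$, so the equation gives $\alpha^*\varphi\le\psi$ there. Letting $\varepsilon\to0$, we get $\alpha^*\varphi\le\psi$ on the ball.

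So the upper semicontinuous regularization $\varphi'$ of $\sup_\alpha\alpha^*\varphi$ is a psh weight with $\varphi'\ge\varphi$. It descends to $Z$, because $\pi_1(Z)$ normalizes $\operatorname{Aut}^0D$. By Bedford–Taylor theory, maxima and increasing limits of locally bounded subsolutions are subsolutions. Hence
$$\operatorname{vol}(K_Z)\ge\int_U(dd^c\varphi')^n\ge\int_Ue^{\varphi'}|dx|^2\ge\int_Ue^\varphi|dx|^2=\operatorname{vol}(K_Z).$$
Therefore $\varphi'=\varphi$. So $\alpha^*\varphi\le\varphi$ for all $\alpha$, and applying this to $\alpha^{-1}$ gives equality. ∎

*Proof of Theorem 2.* Let $I$ be the group of holomorphic isometries of $(\hat U,dd^c\varphi)$. It is a Lie group acting properly, and it contains $\pi_1(Z)$ and $\operatorname{Aut}^0D$. The holomorphic vector fields generating $I^0$ extend over the universal cover of $M_{\rm can}$ by normality. So they span a symmetry algebra on $Z$.

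Apply Lemma 7 to this algebra, to get $\tilde Z=D_1\times N_1$ and $\hat U=D_1\times N_1^\circ$. The generators of $I^0$ are complete vector fields on $D_1$. Together with Lemma 8, this shows that $I^0=\operatorname{Aut}^0D_1$.

The discrete group $I/I^0$ acts properly on $N_1^\circ$. Let $\Gamma_1\subset\operatorname{Aut}^0D_1$ be the kernel of the action of $\pi_1(Z)$ on $N_1$. For a suitable small open set $O\subset N_1^\circ$, the product $(\Gamma_1\backslash D_1)\times O$ embeds in $U$. The volume form is $I^0$-invariant and $U$ has finite volume, so $\Gamma_1$ is a lattice.

By Borel density, $\Gamma_1$ has finite index in its normalizer. So the elements of $\pi_1(Z)$ which act on $D_1$ as elements of $\Gamma_1$ form a subgroup of finite index. This subgroup is the product of $\Gamma_1$ with a group acting only on $N_1$. After a finite covering, $\Gamma_1\backslash D_1$ is therefore a factor of $Z$.

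The subgroup $\operatorname{Aut}^0D\subset\operatorname{Aut}^0D_1$ is normalized by $\Gamma_1$, so is normal by Borel density. Hence $D$ is a factor of $D_1$. The projection to this factor is $p$, since an $\operatorname{Aut}^0D$-equivariant map to $D$ is determined by the stabilizers of points.

After another covering, write $\Gamma_1$ as a product of irreducible lattices. Let $S$ be the product of the corresponding quotients which involve a factor of $D$. An irreducible lattice projects densely to every proper subproduct of its group. So $Z=S\times Y$, with every $D$-leaf dense in $S$.

It remains to return to $M$. Since $S$ contains no rational curves, the rational map $f\colon M\dashrightarrow S$ is holomorphic. It is equivariant for $\mathfrak g$. Its critical locus is invariant and does not map onto $S$, so is empty by Lemma 2.

Take a general fiber $M_s$. It is birational to $Y$, so we get a birational map $M\dashrightarrow S\times M_s$ over $S$, restricting to the identity on $M_s$. Its graph $\Delta\subset M\times M_s$ is invariant under the flows of $\mathfrak g$ on the first factor. Thus the fibers of $\Delta\to S$ over a $D$-leaf are all isomorphic. Since the leaves are dense, every fiber is irreducible of dimension $\dim M_s$. So the fiber over $s$ is the diagonal.

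Consider the locus where one of the projections from $\Delta$ to $M$ and to $S\times M_s$ has a fiber of positive dimension. It is closed, invariant, and misses the fiber over $s$. By Lemma 2 it is empty. Both projections are then finite and birational onto manifolds, so $M\cong S\times M_s$. ∎

The tori in Theorem 1 come from the next lemma. Call a holomorphic vector bundle *triangular* if it has a filtration by subbundles whose successive quotients are flat line bundles.

**Lemma 9.** *Let $\mathcal E$ be a triangular bundle on a compact Kähler manifold $F$.*

1. *Any morphism $\mathcal E\to\mathcal O_F^k$ has triangular kernel, and its image is a constant subspace.*
2. *Suppose that $K_F$ is pseudoeffective. After a finite covering, the image of any morphism $\mathcal E\to TF$ is the subbundle spanned by a linear subspace of the Lie algebra of a compact complex torus acting locally freely.*

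*Proof.* Given a nonzero map $\mathcal E\to\mathcal O_F$, take the first step of the filtration on which it is nonzero. The corresponding line bundle has degree zero, so maps isomorphically to $\mathcal O_F$. Thus the map is everywhere onto, with triangular kernel. Applying this to the components in turn shows that the kernel in (1) is triangular. Applying it to each linear form on $\mathbb C^k$ shows that the image is constant.

For (2) we use three facts about $F$ and its finite coverings. A nonzero map from a flat line bundle to $TF$ vanishes nowhere [LPT, Theorem 5.1]. A subbundle of $TF$ with $c_1=0$ has a holomorphic complement [LPT, Theorem 5.2]. A flat line subbundle of $TF$ is torsion ([LPT, Theorem 5.2] if $F$ is projective, [DPPT] in general).

By the first fact, $h^0(TF)\le\dim F$. Pass to a finite covering on which $k=h^0(TF)$ is maximal. Write $TF=\mathcal O_F^k\oplus\mathcal Q$, with the first summand spanned by the global vector fields. If $\mathcal E\to\mathcal Q$ were nonzero, some flat line bundle would embed in $\mathcal Q$. Being torsion, it would give an additional vector field on a further covering, a contradiction.

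So $\mathcal E$ maps into $\mathcal O_F^k$, and (1) applies. Since nonzero vector fields have no zeros, $\operatorname{Aut}^0F$ is a compact torus acting locally freely [Fu, Li]. ∎

We also need the Shafarevich morphism [CCE, Théorème 1]. Suppose that a representation of the fundamental group of a compact Kähler manifold has torsion-free image, Zariski dense in a semisimple group. Then there is a holomorphic surjection with connected fibers onto a normal projective variety of general type, such that the representation is trivial on every fiber.

*Proof of Theorem 1.* We can assume that $\mathfrak g\ne0$. After a finite covering, the Zariski closure of the monodromy in $\operatorname{Aut}\mathfrak g$ is connected, and hence so is $L$. Let $\mathfrak r_L$ be the radical of $\mathfrak g_L$, and put $\mathfrak s_L=\mathfrak g_L/\mathfrak r_L$. The monodromy $\rho_1$ on $\mathfrak s_L$ is Zariski dense in the adjoint group of $\mathfrak s_L$. Let $\rho_2$ be the projection of the full monodromy to the adjoint semisimple quotient of its Zariski closure. By Selberg's lemma, we can assume that both have torsion-free image. Let $\operatorname{sh}_i\colon M\to Z_i$ be their Shafarevich morphisms.

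*Step 1: construction of $f$.* By Corollary 6, $\mathfrak r_L$ is tangent to the fibers of $\operatorname{sh}_1$. The local system $\mathfrak s_L$ is trivial near each fiber, so descends to $Z_1$. Let $h$ be holomorphic on a small open set $O\subset Z_1$. For $X\in\mathfrak g_L$, the derivative $X(h\circ\operatorname{sh}_1)$ depends only on the class of $X$ in $\mathfrak s_L$. It is therefore single valued on $\operatorname{sh}_1^{-1}O$, and descends to $O$.

Thus $\mathfrak s_L$ acts on $Z_1$ by multivalued vector fields, possibly with a kernel. Lift them to the functorial resolution and apply Theorem 2. A finite covering of that resolution is a product $S\times Y$. We pull this covering back to $M$, using the bimeromorphic invariance of the fundamental group.

The resulting map $f\colon M\to S$ is holomorphic, as $S$ contains no rational curves, and has connected fibers. It projects $\mathfrak g_L$ to vector fields on $D$ which span $TD$. By Lemma 2 its critical locus is empty. Let $p\colon\tilde M\to D$ be the induced map.

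*Step 2: the map $[a]$ of Lemma 4 is constant along $\mathcal K_1=\mathcal F\cap\ker d\operatorname{sh}_1$.* Since $V_1$ is irreducible and $L$ is connected, the monodromy on $\mathbb P(V_1)$ factors through $\rho_1$. On a smooth fiber of $\operatorname{sh}_1$, the conformal class of the metric of $V_1$ is therefore a single valued pluriharmonic map to a symmetric space of noncompact type. It is constant, because the fiber is compact.

So along the fiber, the metric is a constant one multiplied by the exponential of a pluriharmonic function. Consequently $dd^c\log\|a\|^2$ is there the pullback by $[a]$ of a Fubini–Study form. Proposition 5 shows that this form vanishes along $\mathcal K_1$.

*Step 3: the foliation $\mathcal K=\mathcal F\cap\ker dp$ is negligible.* Take a general point $x\in\tilde M$. Let $\mathfrak p\subset\mathfrak s_L$ be the stabilizer of $p(x)$, which is parabolic by Theorem 2. If $X\in\mathfrak g_L$ maps into $\mathfrak p$, then its projection to $S\times Y$ vanishes at the image of $x$. So $X(x)\in\mathcal K_1$. By Step 2 and equivariance, $\mathfrak p$ fixes $[a](x)$.

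A parabolic subalgebra fixes at most one line in an irreducible module. Hence $[a](x)$ depends only on $p(x)$. Along $\mathcal K$, the section $a$ is therefore a holomorphic multiple of a flat section, and $\log\|a\|$ is psh. Proposition 5, with $\gamma=p$, shows that $\mathcal K$ is negligible.

Since $S$ has general type, $\mathcal K=\mathcal F\cap\ker df$. At general points $\mathfrak g(x)=\mathfrak g_L(x)+\mathcal K_x$. So $df(\mathfrak g(x))\subset TD$ generically, and by continuity everywhere. Equality holds by Step 1. This proves (1).

*Step 4: the tori.* Let $F$ be a connected component of a general fiber of $(f,\operatorname{sh}_2)$. Its normal bundle is trivial. Its canonical bundle is pseudoeffective: restrict a psh weight to almost every fiber, and take weak limits of curvature currents for the other smooth fibers. Being negligible, $\mathcal K$ is tangent to $F$.

On a finite covering of $F$, the monodromy of $\mathfrak g$ lies in a connected solvable group. By the Lie–Kolchin theorem, the flat bundle of $\mathfrak g$ is triangular there. Apply Lemma 9(1) to its evaluation in the normal bundle, and Lemma 9(2) to the evaluation of the kernel in $TF$. We find that $\dim\mathfrak g(x)$ is constant along $F$, so $F\subset M^\circ$. We also find that, on a finite covering of $F$, the leaves of $\mathcal K$ are the orbits of a connected complex Lie subgroup of a torus acting locally freely. This proves (2). ∎

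## 7 Quasihomogeneous geometries

**Definition.** A symmetry algebra is *quasihomogeneous* if $\mathfrak g(x)=T_xM$ at some point, and *transitive* if this holds at every point. A compact complex manifold is *almost homogeneous* if its automorphism group has an open orbit.

**Theorem 3.** *Let $M$ be a compact Kähler manifold with a quasihomogeneous symmetry algebra $\mathfrak g$.*

1. *If $M$ is not uniruled, then $\mathfrak g$ is transitive. A finite covering space of $M$ is a smooth family of complex tori over a compact quotient of a bounded symmetric domain.*
2. *In general, a finite covering space of $M$ is a holomorphic fiber bundle over a manifold as in (1), with rationally connected, almost homogeneous fiber.*

*Proof.* (1) Apply Theorem 1. Since $\mathfrak g$ is quasihomogeneous, $D'$ is a point, and the general leaf of $\mathcal F\cap\ker df$ is open in a fiber of $f$. By dimension, the subgroup in Theorem 1(2) is the whole torus. So this leaf is an entire fiber, is covered by a torus, and lies in $M^\circ$. By Lemma 2, the invariant set $M\setminus M^\circ$ is empty.

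Every fiber of $f$ now has vanishing real Chern classes, and so is covered by a torus by Yau's theorem (see [M1, §3]). As $S$ is aspherical, the fundamental group of a fiber embeds as a normal subgroup of $\pi_1(M)$. Its translation lattice $\Lambda$ is characteristic, and the finite quotient by $\Lambda$ acts faithfully on $\Lambda$. The kernel of $\pi_1(M)\to GL(\Lambda/3\Lambda)$ therefore meets the group of the fiber exactly in $\Lambda$. The corresponding covering space is a family of tori over a finite covering of $S$.

(2) We can assume that the monodromy is torsion-free. The maximal rationally connected fibration of $M$ is almost holomorphic, its general fibers are simply connected, and its base is not uniruled [Ca, GHS]. We need a Kähler model of the base on which $\mathfrak g$ acts.

The general fibers lift to compact submanifolds of $\tilde M$. These lifts fill a dense open subset of an irreducible component of the cycle space of $\tilde M$. Let $\mathcal C$ be the normalization of that component. Local flows move compact cycles, so $\mathfrak g$ acts on $\mathcal C$ by vector fields. The cycles in $\mathcal C$ are connected and of fixed volume, and hence of bounded diameter. By Bishop's compactness theorem, $\pi_1(M)$ acts on $\mathcal C$ properly and cocompactly. Its stabilizers are finite, so act trivially on $\mathfrak g$.

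Thus $\mathfrak g$ defines a locally constant sheaf of vector fields on $\mathcal C/\pi_1(M)$. This quotient is a model of the base. It maps finitely to the cycle space of $M$, so is Kähler [V]. Its functorial resolution $R$ is a non-uniruled compact Kähler manifold, on which $\mathfrak g$ induces a quasihomogeneous symmetry algebra.

By (1), this algebra is transitive and $R$ contains no rational curves. So $M\dashrightarrow R$ is holomorphic, and by equivariance it is a submersion. Its fibers are simply connected, so $\mathfrak g$ is single valued near each of them. The flows of $\mathfrak g$ then trivialize the fibration locally. Finally, the elements of $\mathfrak g$ which vanish at a point of $R$ act on the fiber over it with an open orbit. ∎

**Remark.** Toric varieties show that transitivity fails for uniruled manifolds.

**Corollary 10.** *On a non-uniruled compact Kähler manifold, a holomorphic rigid geometric structure or Cartan geometry which is locally homogeneous on some nonempty open set is locally homogeneous everywhere.*

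*Proof.* Apply Theorem 3(1) to its Killing fields. ∎

The last corollary assumes no symmetry at all.

**Corollary 11.** *Suppose that a non-uniruled compact Kähler manifold bears a holomorphic rigid geometric structure of algebraic type. Then the very general fiber of its algebraic reduction is bimeromorphic to a manifold covered by a complex torus.*

*Proof.* The statement is unchanged by finite coverings. Apply Theorem 1 to the Killing fields. A very general fiber $A$ of the algebraic reduction is generically tangent to $\mathcal F$ [D2]. It lies in a fiber of $f$, because $S$ is projective. So $A$ lies in the image of an immersed torus. Hence its normalization has a finite covering by the normalization of a subvariety $A'$ of that torus.

Very general fibers of algebraic reductions have Kodaira dimension at most zero [U, §12]. Subvarieties of tori with this property are translates of subtori [U, §10]. So $A'$ is a torus. ∎

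## 8 Conclusion

Theorems 1–3 describe the orbits of the local symmetries of holomorphic rigid structures on non-uniruled compact Kähler manifolds, and the quasihomogeneous case on all compact Kähler manifolds. They do not classify Cartan geometries with few or no local symmetries.

We conjecture that every compact Kähler manifold with a holomorphic Cartan geometry has a finite covering space with a transitive symmetry algebra, which need not preserve the geometry. Theorem 3 would then describe all such manifolds. A Cartan geometry gives a bundle of Lie algebras with a holomorphic connection, mapping onto the tangent bundle, much as a symmetry algebra does. However, this connection can be curved, and we know of no substitute in that setting for the pluriharmonic metrics used in Proposition 5.
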